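\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Harmonic maps from $B^3$ to $S^2$ with prescribed singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\newtheorem{defin}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\de}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\M}[1]{\mathcal{#1}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}
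\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
We show that the singular set of a finite energy harmonic map from $B^3$ into $S^2$ can be prescribed. Let $g$ be any smooth non-constant boundary datum, and let $K\neq\emptyset$ be a relatively closed subset of the ball, no open piece of which lies on a line. Then some weakly harmonic extension of $g$ is smooth outside $K$ and discontinuous at every point of $K$. For suitable $g$, every finite configuration of points and non-zero degrees occurs as well.

Both results come from a sharp compactness criterion for the problem of Brezis, Coron and Lieb under a Dirichlet condition. When the energy is minimized among maps with given point defects, compactness fails exactly when it is optimal to carry one unit of charge from one defect to another along a straight segment. No symmetry is assumed.
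\end{abstract}

\section{Introduction}

\subsection*{The relaxed energy with prescribed defects}

Throughout, $\Omega\subset\R^3$ is a smooth bounded domain whose boundary has positive principal curvatures, for instance the ball $B^3$. Given $g\in C^\infty(\de\Omega,S^2)$, let $H^1_g$ be the set of maps in $H^1(\Omega,S^2)$ with trace $g$. Put
$$e(u):=\tfrac14|\nabla u|^2,\qquad E(u):=\int_\Omega e(u),$$
$$\bb(u):=\tfrac12\big(u\cdot\de_2u\wedge\de_3u,\ u\cdot\de_3u\wedge\de_1u,\ u\cdot\de_1u\wedge\de_2u\big).$$
With this normalization $|\bb(u)|\le e(u)$. A \emph{charge} is a finite sum $P=\sum d_i\delta_{a_i}$ with $a_i\in\Omega$, $d_i\in\mathbb Z$ and $\sum d_i=\deg g$. We write $A$ for its support. Let $\M C(P)$ be the set of maps in $H^1_g$ which are continuous on $\overline\Omega\setminus A$ and have degree $d_i$ around $a_i$, so that $\dive\bb(u)=2\pi P$. The question raised by the work of Brezis, Coron and Lieb \cite{bcl} is whether
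$$m(P):=\inf_{\M C(P)}E$$
is attained. The class $\M C(P)$ is not weakly closed. Following Bethuel, Brezis and Coron \cite{bbc} one therefore considers
$$F_P(u):=E(u)+2\pi\Sigma(u,P),\qquad \Sigma(u,P):=\frac1{2\pi}\sup_{\|\nabla\xi\|_\infty\le1}\int_\Omega(\bb(v)-\bb(u))\cdot\nabla\xi,$$
where $v\in\M C(P)$ is arbitrary. Then $\min_{H^1_g}F_P=m(P)$, and consequently
\begin{equation}\label{lip}
|m(P)-m(P-\delta_x+\delta_y)|\le2\pi|x-y|\qquad\text{for }x,y\in\Omega.
\end{equation}

\subsection*{Earlier results and an obstruction}

For constant $g$ and $P\ne0$ the infimum $m(P)$ is not attained \cite{bcl}. For general $g$, the theory of Giaquinta, Modica and Sou\v cek \cite{gms} shows that minimizers of $F_P$ are smooth outside a closed set of dimension at most one. Finitely many singularities are obtained if the coefficient of $\Sigma$ is lowered \cite{bb}, or under axial symmetry \cite{hlp,dww}. Even for $P=0$ the problem is listed as open in \cite[Problems 4.2--4.4]{brezis} and in \cite{riv26}.

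Accordingly, singular sets have been prescribed only in special cases. Poon \cite{poon} placed one singularity at an arbitrary point when $g$ is the identity. Hardt, Lin and Poon \cite{hlp} treated points on an axis of symmetry, and Rivi\`ere \cite{riv91} a segment of that axis. By inserting infinitely many dipoles, Rivi\`ere \cite{riv95} proved that every non-constant $g$ has an everywhere discontinuous harmonic extension. Without a regularity theory, that method cannot keep a given region free of singularities. See also \cite{jly} for a recent construction of stationary maps with prescribed singular sets. Here the flat metric and the round target are fixed.

Inserting a dipole saves energy where the map has non-zero derivative across the dipole. Martinazzi \cite{mar} showed, in the $n$-axially symmetric class with $n\ge2$, that along a line where this derivative vanishes a concentrated segment can really be part of a non-constant minimizer. Instead of trying to remove concentration locally, we shall prove that it propagates along a straight line until it reaches the defects.

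\subsection*{Our results}

\begin{defin}
A charge $P$ is \emph{indecomposable} if
\begin{equation}\label{indec}
m(P)<m(P-\delta_x+\delta_y)+2\pi|x-y|
\end{equation}
for all distinct $x,y\in A$.
\end{defin}

\begin{trm}\label{trm1}
A charge $P$ is indecomposable if and only if every minimizer of $F_P$ belongs to $\M C(P)$. In this case every minimizing sequence in $\M C(P)$ is precompact in $H^1$, and $m(P)$ is attained by a harmonic map in $C^\infty(\overline\Omega\setminus A,S^2)$.
\end{trm}

Call a set $K$ \emph{nowhere collinear} if no non-empty relatively open subset of $K$ is contained in a line. Such a set has no isolated points.

\begin{trm}\label{trm2}
Let $g$ be non-constant and let $K\ne\emptyset$ be a relatively closed, nowhere collinear subset of $\Omega$. Then there is a weakly harmonic map $u\in H^1_g$ which is smooth on $\overline\Omega\setminus\overline K$ and essentially discontinuous at every point of $K$.
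\end{trm}

Thus knots without straight arcs, surfaces, solid regions and Cantor sets in general position are singular sets, for every non-constant datum. The case $K=\Omega$ is Rivi\`ere's theorem. For finite sets we obtain the following.

\begin{cor}\label{cor}
\emph{(i)} If $\deg g\neq0$ and $a\in\Omega$, then $g$ has a harmonic extension whose only singular point is $a$.

\emph{(ii)} Given distinct points $a_i\in\Omega$ and integers $d_i\neq0$, $1\le i\le N$, there is $g$ for which $\sum d_i\delta_{a_i}$ is indecomposable. Hence some harmonic map has exactly these singular points and degrees.

\emph{(iii)} For every $g$ and $P$, the functional $F_P$ has a minimizer which is smooth on $\overline\Omega\setminus A$.
\end{cor}

Some restriction on isolated points is unavoidable. By Liao's theorem \cite{liao}, a ball of radius $r$ whose centre is its only singular point carries energy at least $cr$. So the distances from the isolated points of a singular set $K$ to the rest of $K\cup\de\Omega$ are summable. We do not know whether Theorem \ref{trm2} holds for perfect sets with collinear pieces. This is exactly where the obstruction of \cite{mar} can occur.

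\subsection*{Some notation and known facts}

We write $\dd(x)$ for the distance from $\de\Omega$, $\nu$ for the outer normal, $G(x)=1/(4\pi|x|)$, and
$$M(u):=\tfrac14(\de_iu\cdot\de_ju)_{ij},\qquad T(u):=e(u)I-2M(u).$$
An integer rectifiable $1$-current $L$ has mass measure $\|L\|$ and unit tangent $\mathbf t$, and $\vec L:=\mathbf t\|L\|$. We use the following results.

\begin{itemize}
\item[(A)] $F_P(u)$ is the least value of $\liminf E(u_k)$ over sequences $u_k\rightharpoonup u$ in $\M C(P)$, which may be taken smooth off $A$. Minimizers of $F_P$ are weakly harmonic. See \cite{bbc,gms}. The proof in \cite{bbc} approximates $u$ by maps with finitely many singularities and inserts dipoles along a minimal connection, and is the same for every $P$.
\item[(B)] If continuous maps $u_k$ into $S^2$ converge weakly in $H^1$ to $u$ on an open set, then along a subsequence $\bb(u_k)dx\rightharpoonup\bb(u)dx+2\pi\vec L$, with $L$ integer rectifiable \cite{gms,GMS2}.
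\item[(C)] A stationary harmonic map on $B_r$ with $r^{-1}\int_{B_r}e$ small is smooth on $B_{r/2}$, and $e\le Cr^{-3}\int_{B_r}e$ there \cite{evans,schoen}.
\item[(D)] Continuous weakly harmonic maps into $S^2$ are analytic. They are smooth up to the boundary if they are continuous up to it and the data are smooth. See \cite{su,lw}.
\end{itemize}

\section{Proof of Theorem \ref{trm1}}

\subsection*{Strategy of the proof}

We first exclude concentration at $\de\Omega$, using convexity. We then treat $P=0$, by comparing a map with a Gaussian superposition of its translates. This competitor takes values in an infinite dimensional projective space, and is brought back to $S^2$ by a random projection. Averaging over projections goes back to \cite{cg}; see \cite{ggz} for projective targets.

The case $P=0$ lets us replace any minimizing sequence, away from $A$, by smooth stable harmonic maps. For these we derive a second variation inequality weighted by the Newtonian potential of the energy. It shows that a line of concentration cannot end. The use of limit measures follows \cite{gms,lin}.

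\subsection*{Some preliminary lemmas}

Let $(u_k)\subset\M C(P)$ be a minimizing sequence. Along a subsequence $u_k\rightharpoonup u$, and $M(u_k)dx\rightharpoonup M$ as measures on $\overline\Omega$. Set $\mu:=\tr M$ and $T:=\mu I-2M$. Extend all $u_k$ across $\de\Omega$ by one fixed map and apply (B) away from $A$. This gives a current $L$ in $\overline\Omega$ with
\begin{equation}\label{conn}
2\pi L(d\xi)=\int_\Omega(\bb(v)-\bb(u))\cdot\nabla\xi,\qquad v\in\M C(P).
\end{equation}
The identity holds first for smooth $\xi$ locally constant near $A$, and then for all smooth $\xi$ by approximation. Hence $\Sigma(u,P)\le\mass(L)$. The measure $\mu$ dominates the mutually singular measures $e(u)dx$ and $2\pi\|L\|$, so
$$m(P)=\mu(\overline\Omega)\ge E(u)+2\pi\mass(L)\ge F_P(u)\ge m(P).$$
Therefore $u$ minimizes $F_P$, and
\begin{equation}\label{struct}
\mu=e(u)dx+2\pi\|L\|,\qquad\mass(L)=\Sigma(u,P).
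\end{equation}
By (A) every minimizer arises in this way. Let $v_0:\overline\Omega\to\R^3$ be the componentwise harmonic extension of $g$.

\begin{lemma}\label{var}
Let $X$ be a smooth vector field vanishing near $A$, and set $T[X]:=\int\nabla X:dT$.

\emph{(i)} If $X$ has compact support in $\Omega$, then $T[X]=0$.

\emph{(ii)} If $X$ is tangent to $\de\Omega$, then $|T[X]|\le C\int|X|d\mu+C\|X\|_{H^1}\mu(\supp X)^{1/2}$.

\emph{(iii)} If $X=\omega\nu$ on $\de\Omega$ with $\omega\ge0$, then $T[X]\le C\int_{\de\Omega}\omega$.

\noindent The constant depends only on $\Omega$ and $g$.
\end{lemma}

\begin{proof}
Composition with $\phi_s=\mathrm{id}+sX+O(s^2)$ changes the energy by $-s\int\nabla X:T(u_k)+O(s^2)$, uniformly in $k$. This gives (i).

For (ii), let $\phi_s$ be the flow of $X$ and compare $u_k$ with $w/|w|$, where $w=u_k\circ\phi_s+v_0-v_0\circ\phi_s$. Up to $O(s^2)$, the correction $v_0-v_0\circ\phi_s$ is bounded by $C|s||X|$, and its gradient by $C|s|(|X|+|\nabla X|)$.

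For (iii), extend $u_k$ constantly along the outer normals and compare it with $u_k\circ(\mathrm{id}+sX)$, $s>0$. This map has trace $g$, and the added layer has energy at most $Cs\int_{\de\Omega}\omega+O(s^2)$. In each case let $k\to\infty$ and then $s\to0$.
\end{proof}

Given $y$, let $\varrho:=|x-y|$ and $\varphi_s:=(s^2+\varrho^2)^{1/2}$. Let $\mu^y:=M(\nabla\varrho,\nabla\varrho)$ be the radial part of the energy. Then
\begin{equation}\label{rad}
\nabla^2\varphi_s:T=\frac{s^2}{\varphi_s^3}\,\mu+\frac{2\varrho^2}{\varphi_s^3}\,\mu^y\ge0.
\end{equation}
Testing with $X=\zeta\nabla\varphi_s$, where $\zeta$ is a cut-off between $B_r(y)$ and $B_{2r}(y)$, we get for $s\le r$
\begin{equation}\label{mon}
\frac{\mu(B_s(y))}s+\int_{B_r(y)}\frac{d\mu^y}\varrho\le C\Big(\frac{\mu(B_{2r}(y))}r+r^2\Big).
\end{equation}
If $B_{2r}(y)\subset\Omega\setminus A$, this follows from (i) and the term $r^2$ can be dropped. It also holds for $y\in\de\Omega$ and small $r$. In that case replace $x-y$ in $\nabla\varphi_s=(x-y)/\varphi_s$ by a tangent field which differs from it by $O(\varrho^2)$, with gradient $I+O(\varrho)$. Then $\|X\|_{H^1}\le Cr^{1/2}$ and (ii) applies. Combining the two cases bounds $\mu(B_s(y))/s$ in the same way, with $12r$ in place of $2r$, for all $y$ near $\de\Omega$.

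Since $\|L\|$ has density at least one $\|L\|$-a.e., \eqref{struct}, \eqref{mon} and (C) give $\ve_0>0$ such that for $B_r(y)\subset\Omega\setminus A$
\begin{equation}\label{eps}
\mu(B_r(y))\le\ve_0r\ \Longrightarrow\ L=0,\ u\in C^\infty\ \text{and}\ e(u)\le Cr^{-3}\mu(B_r(y))\ \text{in }B_{r/2}(y).
\end{equation}
The \emph{concentration set} $S$ consists of the $y\in\Omega\setminus A$ with $\liminf_{r\to0}\mu(B_r(y))/r>0$. It is relatively closed, and $\mu(B_r(y))>\ve_0r$ for $y\in S$ and all admissible $r$. The measure $e(u)dx$ has zero $1$-density $\M H^1$-a.e., so
\begin{equation}\label{SL}
\M H^1\llcorner S\le\|L\|.
\end{equation}

We also need a bound on potentials. Suppose that $\mu(B_s(x))\le Cs$ for all $s$ and all $x$ in a convex region, and let $U=G*\mu$. Truncating $G$ at distance $t$ gives a function $U_t\le U$ with $|\nabla U_t|\le C/t$ in that region. If $\mu(B_t(y))\le\ve_0t$, then \eqref{eps} gives $U(y)\le U_t(y)+C$. Hence in this case
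\begin{equation}\label{pot}
U(y)\le C+C/t,\qquad U(y')\ge U(y)-C(1+|y'-y|/t).
\end{equation}

\subsection*{No concentration at the boundary}

\begin{prop}\label{bdry}
In a neighbourhood of $\de\Omega$ in $\overline\Omega$ the map $u$ is smooth and $L=0$.
\end{prop}

\begin{proof}
Fix $x_0\in\de\Omega$ and write $B_r=B_r(x_0)$. Put
$$\theta(r):=\frac1{r^2}\int_{B_r}\dd\,d\mu,\qquad j(r):=\frac1{r^2}\int_{B_r}\dd\,d\mu^{x_0},\qquad\beta(r):=r+r\int_r^\infty\frac{\theta(s)}{s^2}ds.$$

\step1 Let $0<\kappa_1\le\kappa_2$ be the principal curvatures at $x_0$, and let $q:=\dd-\frac{\kappa_2}2\dd^2$. The eigenvalues of $-\nabla^2q(x_0)$ are $\kappa_1,\kappa_2,\kappa_2$. Since $M\ge0$, it follows that $-\nabla^2q:T\ge\frac{\kappa_1}2\mu$ near $x_0$. Lemma \ref{var}(iii) with $X=q\nabla\omega-\omega\nabla q$ gives
\begin{equation}\label{green}
\int q\,\nabla^2\omega:dT+\frac{\kappa_1}2\int\omega\,d\mu\le C\int_{\de\Omega}\omega
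\end{equation}
for $0\le\omega\in C^2$ supported near $x_0$.

First take $\omega=\zeta\varphi_s$, where $\varphi_s$ is centred at $y\in B_r$, $s\le r$, and $\zeta$ is a cut-off between $B_{2r}$ and $B_{3r}$. With $\lambda:=r\theta(3r)+r^3$, \eqref{rad} yields
\begin{equation}\label{wmor}
\int_{B_s(y)\cap B_{2r}}\dd\,d\mu\le C\lambda s\qquad\text{for }y\in B_r,\ s>0.
\end{equation}
(For $s\ge r$ this is trivial.)

Next take $\omega=f(\varphi_s)$ centred at $x_0$, with $f(\varrho)=(R-\varrho)_+^3$, and let $s\to0$. As $q\le\varrho$, dominated convergence turns the first term of \eqref{green} into
$$\int q\,\big[f''d\mu-2(f''-f'/\varrho)\,d\mu^{x_0}\big].$$
Dividing by $R^3$ and summing over dyadic annuli, we obtain
\begin{equation}\label{key}
\theta(R/2)+\mu(B_{R/2})\le C\sup_{r\le R}j(r)+CR^2.
\end{equation}
By \eqref{mon}, $\ve(r):=\mu^{x_0}(B_r)/r\to0$. Since $j\le\ve$, also $\theta(r)\to0$ and $\beta(r)\to0$.

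\step2 We claim that, as $r\to0$,
\begin{equation}\label{jest}
j(r)\le o(1)\big(\theta(3r)+r^2\big)+C\beta(r)^2.
\end{equation}
Let $N$ be large. The region $\{\dd\le N\lambda\}$ contributes at most $N\lambda r\ve(r)$ to $r^2j(r)$. If $x\in B_r$ and $\dd(x)>N\lambda$, then $\mu(B_{\dd(x)/2}(x))\le C\lambda$ by \eqref{wmor}, so \eqref{eps} applies there.

The Green function of $\Omega$ satisfies
$$|\nabla_xG_\Omega(x,y)|\le C\min\{|x-y|^{-2},\dd(y)|x-y|^{-3}\},$$
see \cite{gw}. We write $u=v_0+\int G_\Omega(\cdot,y)|\nabla u|^2u\,dy$ and use \eqref{eps} on $B_{\dd(x)/4}(x)$. This gives
$$|\nabla u(x)|\le CQ(x)+C\frac{\beta(r)}r,\qquad Q(x):=\int_{B_{2r}}\frac{\dd(y)\,d\mu(y)}{(\dd(x)+|x-y|)^3}.$$
By \eqref{wmor}, $Q\le C\lambda/\dd^2$. The integral of $(t+|x-y|)^{-3}$ over the convex surface $\{\dd=t\}$ is at most $C/t$. Hence
$$\int_{B_r\cap\{\dd>N\lambda\}}\dd\,Q^2\le C\lambda\int_{B_{2r}}\dd\,d\mu\int_{N\lambda}^\infty\frac{dt}{t^2}\le\frac{Cr\lambda}N.$$
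Thus $j(r)\le C(N\ve(r)+1/N)\lambda/r+C\beta(r)^2$. Letting $N\to\infty$ slowly as $r\to0$ proves \eqref{jest}.

\step3 For $r_1>0$ and $c\in\{\frac34,\frac32\}$, put $w(r):=\max\{r,r_1\}^c$ and $\Lambda:=\sup\theta/w<\infty$.

For $c=\frac34$ we have $\beta\le C(1+\Lambda)w$. Since $\theta(3r)\le C\beta(r)\to0$, \eqref{jest} gives $j\le o(1)(1+\Lambda)w$, with $o(1)$ independent of $r_1$. By \eqref{key}, $\Lambda\le\Lambda/2+C$. Letting $r_1\to0$ we find $\theta+\beta\le Cr^{3/4}$ for small $r$.

For $c=\frac32$, \eqref{jest} now gives $j\le(o(1)\Lambda+C)w$, and the same absorption yields $\theta\le Cr^{3/2}$. By \eqref{jest} and \eqref{key} once more, $\mu(B_R)\le CR^{3/2}$.

\step4 Given $\ve>0$, \eqref{mon} now shows that $\mu(B_s(x))\le\ve s$ for all $x$ near $x_0$ and all small $s$. So $L=0$ near $x_0$, and $u$ is smooth at nearby interior points with $|\nabla u|\le C\sqrt\ve/\dd$. Poincar\'e's inequality for $u-v_0$ on balls centred at the boundary then gives $|u-v_0|\le C\sqrt\ve$ near $x_0$. Thus $u$ is continuous up to $\de\Omega$, and (D) applies.
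\end{proof}

\subsection*{The case without defects}

Let $\M H$ be a complex Hilbert space, with product linear in the first entry. For a smooth map $\Phi$ into $\M H\setminus\{0\}$ put
$$W:=\frac{\langle\nabla\Phi,\Phi\rangle}{|\Phi|^2}=\nabla\rho+i\alpha,\qquad h_{ij}:=\frac{\langle\de_i\Phi,\de_j\Phi\rangle}{|\Phi|^2}-W_i\overline W_j,\qquad e(\Phi):=\tr h,$$
where $\rho=\log|\Phi|$. Then $h\ge0$ and $\de_j\alpha_i-\de_i\alpha_j=2\im h_{ij}$.

Suppose that $\M H=\C^2$ and that $\Phi$ lifts $u=[\Phi]$, a map into $\mathbb{CP}^1=S^2$. Then $h=z\otimes\bar z$ has rank at most one, $\re h=M(u)$, and with the appropriate orientation $\curl\alpha=\bb(u)$.

For Hermitian matrices define
$$\mm(h,h'):=\tr h\,\tr h'-2\im h:\im h',$$
so that $\mm(h,h)=e^2-|\curl\alpha|^2$. For $z,v\in\C^3$, with bilinear dot and cross products, Lagrange's identities give
\begin{equation}\label{alg1}
\mm(z\otimes\bar z,v\otimes\bar v)=|z\times v|^2+|z\cdot v|^2\ge|z\cdot z|\,|v\cdot v|.
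\end{equation}
Moreover $T(u)v=\bar z\times(v\times z)-\bar z\,(z\cdot v)$, whence
\begin{equation}\label{alg2}
|T(u)v|^2\le2e(u)\,\mm(h,v\otimes\bar v).
\end{equation}

\begin{lemma}\label{crofton}
Let $\Phi:\overline\Omega\to\M H\setminus\{0\}$ be smooth, with values in a fixed subspace $\C^2$ on $\de\Omega$, and with $[\Phi]=g$ there. Then $\deg g=0$ and $m(0)\le\int_\Omega e(\Phi)$.
\end{lemma}

\begin{proof}
By approximation we may assume $\M H=\C^2\oplus\C^N$. Let $\gamma\in\C^2$ and $\Gamma\in\C^{2\times N}$ have independent standard complex Gaussian entries, and put $\Pi(\psi,\phi):=\psi+\Gamma\phi/|\gamma|$. By unitary invariance, $|\gamma||\Pi\zeta|$ has the same law as $|\gamma||\zeta|$ for every $\zeta\in\M H$. Hence
$$\E\log|\Pi\zeta|^2=\log|\zeta|^2.$$
The function $\lambda\mapsto\log|\Pi(\zeta+\lambda v)|^2$ is subharmonic on $\C$. Apply Fatou's lemma to its mean over $\{|\lambda|=r\}$ minus its value at $0$, divided by $r^2$. With $\zeta=\Phi$ and $v=\de_i\Phi$ this gives $\E\,e(\Pi\Phi)\le e(\Phi)$ at every point.

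Where $\phi\ne0$, the condition $\Pi\Phi(x)=0$ has real codimension $4>3$ in $\Gamma$, and where $\phi=0$ it fails. So almost surely $[\Pi\Phi]$ is a smooth extension of $g$.
\end{proof}

Now let $u:\R^3\to S^2$ be smooth and constant outside a ball. Choose its lift $\Phi$ with $\rho=-G*e(u)$ and $\alpha=\curl G*\bb(u)$, so that
$$\dive W=e(u),\qquad|\Phi|\le1.$$
Let $\gamma_\tau$ be the heat kernel, $t:=\sqrt\tau$, and $\M H:=L^2(\gamma_1\,dx;\C^2)$, which contains $\C^2$ as the constants. Define
$$\Phi_\tau(x):=\Phi(x+t\,\cdot\,)\in\M H,$$
and
\begin{equation}\label{sigma}
N:=\gamma_\tau*|\Phi|^2,\qquad p(x,y):=\frac{\gamma_\tau(x-y)|\Phi(y)|^2}{N(x)},\qquad\sigma:=\frac{\gamma_\tau*|\Phi|}{\sqrt N}\le1.
\end{equation}

\begin{lemma}\label{gauss}
With the integrand taken to be $0$ where $e(u)(y)=0$,
$$2\int_0^{\tau_0}\!\!\iint\frac{|T(u)(y)\nabla\sigma(x)|^2}{e(u)(y)}\,p(x,y)\,dx\,dy\,d\tau\le\int_{\R^3}\big(e(\Phi)-e(\Phi_{\tau_0})\big).$$
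\end{lemma}

\begin{proof}
Let $\E$ be the average in $y$ with respect to $p(x,\cdot)$. The index $\tau$ marks quantities attached to $\Phi_\tau$. Then $\rho_\tau=\frac12\log N$ and $W_\tau=\E W$. With $V:=W-W_\tau(x)$ we have
$$h_\tau=h'+h'',\qquad h':=\E h,\qquad h'':=\E\,V\otimes\overline V.$$
For any function $f$ independent of $\tau$,
$$\nabla\E f=\E\nabla f+\E[f(V+\overline V)],\qquad\M D\,\E f=0,\quad\text{where }\M D:=\de_\tau-\Delta-4\nabla\rho_\tau\cdot\nabla.$$
The first formula and $\dive W=e$ give $\dive W_\tau=e_\tau+\kappa$, where $\kappa:=\E\,V\cdot V$. The second, applied to $e_\tau=\E(e+|W|^2)-|W_\tau|^2$, gives $\M De_\tau=2|\nabla W_\tau|^2$.

Since $\nabla^kW_\tau=O(|x|^{-2-k})$ and $e_\tau=O(|x|^{-4})$, we may integrate by parts. Using $\Delta\rho_\tau=e_\tau+\re\kappa$,
\begin{align*}
\frac d{d\tau}\int e_\tau&=\int\Big(-4e_\tau(e_\tau+\re\kappa)+2|e_\tau+\kappa|^2+2|\curl\alpha_\tau|^2\Big)\\
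&=-2\int\big(\mm(h_\tau,h_\tau)-|\kappa|^2\big).
\end{align*}
By \eqref{alg1}, $\mm(h',h')\ge0$ and $\mm(h'',h'')\ge(\E|V\cdot V|)^2\ge|\kappa|^2$. So the derivative is at most $-4\int\mm(h',h'')$.

Finally $\nabla\sigma(x)=N^{-1/2}\int\gamma_\tau(x-\cdot)\,|\Phi|\re V$. By Cauchy--Schwarz and \eqref{alg2},
$$|T(u)(y)\nabla\sigma(x)|^2\le2e(u)(y)\,\mm(h(y),h''(x)).$$
Divide by $e(u)(y)$ and average in $y$.
\end{proof}

\begin{prop}\label{zero}
If $\deg g=0$, every minimizer $u$ of $F_0$ is smooth on $\overline\Omega$.
\end{prop}

\begin{proof}
By Proposition \ref{bdry}, $u$ is smooth and $L=0$ near $\de\Omega$. Apply (A) on a slightly smaller convex domain. This gives a smooth minimizing sequence $u_k\rightharpoonup u$ with $u_k=u$ outside some $\Omega'\Subset\Omega$. We work with this sequence, so $S$ is compact. Extend all $u_k$ to $\R^3$ by one smooth map, constant outside $B_R$, and extend $\mu$ accordingly. Then $\mu(B_s(x))\le Cs$ for all $x$ and $s$. Let $\Phi=\Phi^k$ be the lift of $u_k$ chosen above.

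\step1 We claim that for small $\tau$, with $C$ independent of $k$,
\begin{equation}\label{cost}
\int_{\R^3}\big(e(\Phi)-e(\Phi_\tau)\big)\le E(u_k)-m(0)+C\tau.
\end{equation}
Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on a neighbourhood $\Omega''$ of $\overline{\Omega'}$, and let $Z:=\overline B_R\setminus\Omega''$. Away from $\overline{\Omega'}$, the functions $\rho$, $W$ and $\Phi$ are bounded with all their derivatives, uniformly in $k$.

The proof of Lemma \ref{gauss} shows that $\int\E|V|^2dx\le C$ for $\tau=1$. As $N\le1$, there is $x\in\Omega$ such that $\int_{B_R}|\Phi|^2|W-W_1(x)|^2\le C$. Restricting this integral to $Z$ bounds $W_1(x)$. Since $|\nabla\Phi|^2=|\Phi|^2(e+|W|^2)$, we get $\|\nabla\Phi\|_{L^2(\Omega)}\le C$.

It follows that $D:=\Phi_\tau-\Phi$ is $O(\sqrt\tau)$ in $C^1(Z;\M H)$. Its projection onto the constants is $\gamma_\tau*\Phi-\Phi$, which is $O(\tau)$ in $C^1(Z)$. Only this projection enters the linearization of $e$ at $\Phi$. Therefore on $Z$
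$$e(\Phi+\chi D)=e(\Phi)+O(\tau),\qquad e(\Phi_\tau)=e(\Phi)+O(\tau).$$
Lemma \ref{crofton} applied to $\Phi+\chi D$ now gives \eqref{cost}, since $e(\Phi)=0$ outside $B_R$.

\step2 Let $k\to\infty$. Along a subsequence $|\Phi^k|\to\exp(-U)$ a.e., where $U:=G*\mu$. By \eqref{struct} and \eqref{eps} we may also assume $\nabla u_k\to\nabla u$ a.e.\ in $\Omega\setminus S$. Define $N$, $p$, $\sigma$ by \eqref{sigma} with $\exp(-U)$ in place of $|\Phi|$. For fixed $\tau$, the corresponding functions $N$ and $\sigma$ of $u_k$ converge to these in $C^1_{\rm loc}$. Lemma \ref{gauss}, \eqref{cost} and Fatou's lemma give a sequence $\tau\to0$ along which
\begin{equation}\label{gain}
\int_{\Omega\setminus S}\int\frac{|T(u)(y)\nabla\sigma(x)|^2}{e(u)(y)}\,p(x,y)\,dx\,dy\le C.
\end{equation}

\step3 There is $c_0>0$ such that
\begin{equation}\label{detect}
\sigma(x)\ge1-2c_0\ \Longrightarrow\ \mu(B_{5t}(x))<\ve_0t.
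\end{equation}
Indeed, suppose that $\sigma(x)\to1$ along a sequence of points and scales. The subharmonic functions $f:=-U(x+t\,\cdot)-\frac12\log N(x)$ then satisfy $\exp f\to1$ in $L^2(\gamma_1)$. So they are locally bounded above and tend to $0$ in measure, hence in $L^1_{\rm loc}$. Their Laplacians, which are the rescalings of $\mu$, tend to $0$.

Let $\Theta$ be a mollification of $\sigma$ at scale $t$. Let $\eta:=\chi_0(\Theta)$, where $\chi_0\ge0$ is smooth, equals $1$ below $1-2c_0$ and vanishes above $1-c_0$. By \eqref{detect}, $\Theta(y)\ge1-2c_0$ implies $\mu(B_{4t}(y))<\ve_0t$. Hence $\eta=1$ near $S$. Outside $S$ the function $U$ is continuous, so $\sigma\to1$ locally uniformly there. Thus $\supp\eta\cap\overline\Omega$ shrinks to $S$. The set $Y:=\Omega\cap\{\nabla\eta\ne0\}$ is disjoint from $S$, so $\mu(Y)\to0$.

For $y\in Y$ and $|x-y|\le t$, \eqref{pot} gives $N(x)\le C\exp(-2U(y))$, that is, $p(x,y)\ge ct^{-3}$. By Cauchy--Schwarz and \eqref{gain},
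$$\int_\Omega|T\nabla\eta|\le C\int_Yt^{-3}\int_{B_t(y)}|T(u)(y)\nabla\sigma(x)|\,dx\,dy\le C\mu(Y)^{1/2}\to0.$$
Suppose that $x_0\in S$. Use Lemma \ref{var}(i) with $X=\eta\nabla\varphi_s$, where $\varphi_s$ is centred at $x_0$ and $s$ is small. By \eqref{rad},
$$c\,\ve_0\le\int\eta\,\nabla^2\varphi_s:dT\le\int_\Omega|T\nabla\eta|,$$
a contradiction. So $S=\emptyset$.
\end{proof}

\subsection*{Limits of smooth minimizers}

A smooth map will be called a \emph{smooth minimizer} if on every relatively compact ball it minimizes $E$ among continuous maps with the same boundary values. In this subsection $(w_k)$ is a sequence of smooth minimizers with bounded energy on an open set $O$. After passing to a subsequence, $u$, $M$, $\mu$, $L$ and $S$ are defined as before, and $\BB:=\bb(u)dx+2\pi\vec L$.

\begin{lemma}\label{comp}
We have $\mu=e(u)dx+2\pi\|L\|$. Suppose that a pair $(v,L')$ with $\dive(\bb(v)dx+2\pi\vec L')=0$ agrees with $(u,L)$ outside a compact subset of a ball $B\Subset O$. Then
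$$\mu(B)\le\int_Be(v)+2\pi\|L'\|(B).$$
\end{lemma}

\begin{proof}
Shrink $B$ slightly so that $\mu(\de B)=0$ and, along a subsequence, $w_k\rightharpoonup u$ in $H^1(\de B)$. Luckhaus' lemma \cite{luck} gives maps $v_k\to v$ strongly in $H^1(B,S^2)$ with $v_k=w_k$ on $\de B$. By (A),
$$\int_Be(w_k)\le\int_Be(v_k)+\sup_{\|\nabla\xi\|_\infty\le1}\int_B(\bb(w_k)-\bb(v_k))\cdot\nabla\xi.$$
The integral $\int_B\bb(w_k)\cdot\nabla\xi$ is the pairing of $\xi$ with a bounded measure on $\de B$. By Arzel\`a--Ascoli it converges uniformly in $\xi$, and for smooth $\xi$ the limit is
$$\int_B\nabla\xi\cdot d\BB=\int_B\nabla\xi\cdot\big(\bb(v)dx+2\pi\,d\vec L'\big).$$
This proves the inequality. The choice $(v,L')=(u,L)$ gives the identity.
\end{proof}

In particular \eqref{mon}, \eqref{eps} and \eqref{SL} hold in $O$. By (C), the $w_k$ converge smoothly outside $S$.

For a map with $h=z\otimes\bar z$ put $H:=|z\cdot z|=(e^2-|\bb|^2)^{1/2}$. This measures the failure of horizontal conformality. Part (a) of the next lemma uses the device, familiar from \cite{sy}, of rotating a Jacobi field by the complex structure of the target.

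\begin{lemma}\label{stab}
Let $w$ be a smooth minimizer on $B_8$ with energy at most $\Lambda$, and let $U:=G*(e\,1_{B_8})$. Let $\Psi\in C^2_c(B_6)$, and let $\vartheta\ge|\nabla\Psi|$ be Lipschitz with compact support in $B_6$. Then
\begin{align*}
\emph{(a)}&\quad4\int\Psi^2H^2\le\int|\nabla\Psi|^2e,\\
\emph{(b)}&\quad\int U\,T:\nabla^2(\Psi^2)\le\frac94\int\vartheta^2Ue+C(\Lambda)\Lip(\vartheta)^2.
\end{align*}
\end{lemma}

\begin{proof}
(a) Let $\M Q$ be the second variation of $\frac12\int|\nabla w|^2$. Since $\de_iw$ is a Jacobi field, $\M Q(\Psi\de_iw)=\int|\nabla\Psi|^2|\de_iw|^2$. Rotating this field by $\pi/2$ changes only the curvature term. Therefore
\begin{align*}
0\le\sum_i\M Q(\Psi\,w\wedge\de_iw)&=\int|\nabla\Psi|^2|\nabla w|^2+\Psi^2\sum_{i,j}\big(|\de_iw\wedge\de_jw|^2-(\de_iw\cdot\de_jw)^2\big)\\
&=\int4|\nabla\Psi|^2e-16\Psi^2H^2.
\end{align*}

(b) Choose a smooth $\alpha$ on $B_6$ with $\dive\alpha=0$, $\curl\alpha=\bb$ and $\|\alpha\|_{6/5}\le C$. One may take the Biot--Savart field of a cut-off of $\bb$, corrected by a bounded smooth field. Let $\psi$ be a lift of $w$ with $|\psi|=1$ and $\langle\nabla\psi,\psi\rangle=i\alpha$. Put
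$$D_k:=\de_k-i\alpha_k,\qquad\M L:=-\sum D_k^2-e.$$
The harmonic map equation reads $\M L\psi=0$. For compactly supported $\phi$,
$$e(\psi\oplus s\phi)=e+s^2(|D\phi|^2-e|\phi|^2)+O(s^4).$$
So Lemma \ref{crofton} gives $\M L\ge0$.

Let $\rho:=-U$, $W:=\nabla\rho+i\alpha$ and $\phi_j:=D_j\psi+W_j\psi$. Then $\sum|\phi_j|^2=e+|W|^2$. Differentiating $\M L\psi=0$ and using $\dive W=e$, we find $\M L\phi_j=-2\sum_k\de_jW_k\,D_k\psi$. As $\langle D_k\psi,\phi_j\rangle=h_{kj}$,
$$\sum_j\re\langle\M L\phi_j,\phi_j\rangle=-2\nabla^2\rho:M+|\bb|^2=T:\nabla^2\rho-H^2.$$
Test $\M L\ge0$ with $\Psi\phi_j$, and integrate by parts twice using $\dive T=0$. The result is
$$\int U\,T:\nabla^2(\Psi^2)\le\int\vartheta^2(e+|\nabla U|^2+|\alpha|^2).$$

It remains to estimate the right-hand side. We have $\|U\|_2+\|\nabla U\|_{6/5}\le C$ on $B_6$. The identity $\int|\nabla(\vartheta U)|^2=\int\vartheta^2Ue+\int U^2|\nabla\vartheta|^2$ gives
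$$\|\vartheta\nabla U\|_2\le\Big(\int\vartheta^2Ue\Big)^{1/2}+C\Lip\vartheta.$$
Computing the curl and the divergence of $\vartheta\alpha$, and using $L^{6/5}\subset\dot H^{-1}$, we get $\|\vartheta\alpha\|_2\le\|\vartheta\bb\|_{\dot H^{-1}}+C\Lip\vartheta$. Since $G>0$ and $|\bb|\le e=-\Delta U$,
$$\|\vartheta\bb\|_{\dot H^{-1}}\le\|\vartheta e\|_{\dot H^{-1}}\le\|\vartheta\nabla U\|_2+C\Lip\vartheta.$$
Young's inequality gives (b).
\end{proof}

\begin{lemma}\label{cone}
Let $x\in S$. Every limit $(\mu_0,\BB_0)$ of rescalings of $(\mu,\BB)$ at $x$ is carried by a line through the origin, and $\BB_0=n\mu_0$ for a direction $n$ of that line.
\end{lemma}

\begin{proof}
By a diagonal argument the limit comes from rescaled smooth minimizers, still called $w_k$. So Lemma \ref{comp} applies to the limit pair $(u_0,L_0)$. By \eqref{mon} the radial energy of $w_k$ tends to $0$ locally. By Lemma \ref{stab}(a) and scaling, $H(w_k)\to0$ in $L^2_{\rm loc}$.

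It follows that $u_0=\phi(\omega)$, where $\omega=x/|x|$ and $\phi:S^2\to S^2$ is weakly harmonic. Thus $\phi$ is smooth \cite{hel} and, after a reflection of the target, holomorphic of some degree $d\ge0$. Moreover $\BB_0$ is radial and divergence free, so $L_0$ is a finite sum of rays. If $d=0$, then $L_0\ne0$ is a mass minimizing cycle. Any incoming ray is then opposite to any outgoing one, and we are done. Assume $d\ge1$.

\step1 Let $Y$ be a smooth function on the target, and $\chi:=\Delta_{S^2}Y$. For harmonic $w$ we have $Tz=-\bar z(z\cdot z)$, and therefore
$$|\dive(\chi(w)T)|\le CH\sqrt e,\qquad\Delta\big(Y(w)\big)=2\chi(w)e+O(H).$$
Test the first relation for $w_k$ with $\zeta(|x|)v$, where $v\in\R^3$ and $\zeta$ is a cut-off equal to $1$ near $0$. As the radial energy tends to $0$, we get $\int\zeta'\,(\omega\cdot v)\,\chi(w_k)e(w_k)\to0$. By the second relation, $\int Y(u_0)\Delta(\zeta'\,\omega\cdot v)=0$. This means that $\int_{S^2}Y(\phi(\omega))\,\omega\,d\omega=0$.

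Since $Y$ is arbitrary, the area formula shows that the preimages $\omega_1,\dots,\omega_d$ of any regular value satisfy $\sum\lambda_j\omega_j=0$ with all $\lambda_j>0$. In particular $d\ge2$. Normalize $\max\lambda_j=1$. Then $\sum\lambda_j\ge2$, so
\begin{equation}\label{bal}
\Big|\sum\omega_j\Big|=\Big|\sum(1-\lambda_j)\omega_j\Big|\le d-2.
\end{equation}

\step2 We use the splitting competitor of \cite[Section VII]{bcl}. Write $\phi$ as a meromorphic function $f$, in a stereographic coordinate whose pole is a regular value. Put $v:=s(|x|)f(\omega)$ in $B_1$, where
$$s(r):=0\ \text{ for }r\le\ve,\qquad s(r):=\tan\Big(\frac\pi4\,\frac{1-\ve/r}{1-\ve}\Big)\ \text{ for }\ve\le r\le1.$$
The tangential energy drops by $2\pi d\ve$. When the pole is chosen uniformly on $S^2$, the mean radial energy is
$$\frac{\pi^2\ve}{1-\ve}\int_0^1(1+s^2)I(s)\,ds,\qquad I(s):=\int_0^\infty\frac{a\,da}{(1+s^2a)^2(1+a)^2}.$$
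Since $I(1/s)=s^4I(s)$, the integral equals $\int_0^\infty I=\pi^2/8$. Fix a pole for which the radial energy does not exceed its mean.

The map $v$ has singularities of degree one at the points $\ve\omega_j$. The current $L_0$ contains $d$ incoming rays, counted with multiplicity, which cross $\de B_1$ at points $n_1,\dots,n_d$. Replace them in $B_1$ by segments joining the $n_j$ to the $\ve\omega_j$ in some order. Averaged over all orders, the length changes by
$$-\frac\ve d\Big(\sum\omega_j\Big)\cdot\Big(\sum n_j\Big)+O(\ve^2)\le(d-2)\ve+O(\ve^2),$$
by \eqref{bal}. For the best order, the total change of energy is at most
$$2\pi\ve\Big(-d+\frac{\pi^3}{16}+d-2\Big)+O(\ve^2).$$
This is negative for small $\ve$, because $\pi^3<32$. That contradicts Lemma \ref{comp}.
\end{proof}

The next lemma says that an almost straight line of concentration cannot end.

\begin{lemma}\label{clear}
For every $\Lambda$ there is $\ve>0$ with the following property. Let $O=B_8$, $0\in S$, and suppose that
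$$\int_{B_8}e(w_k)\le\Lambda,\qquad\int_{B_8}\big(e(w_k)-\bb_3(w_k)\big)\le\ve.$$
Then the connected component of $0$ in $S\cap\overline B_3\cap\{x_3\ge-1\}$ meets $\de B_3$.
\end{lemma}

\begin{proof}
Suppose not. Then there is $0\le\zeta\in C_c^\infty(B_3)$ which equals $1$ near $0$, and which is locally equal to $0$ or $1$ near $S\cap\{x_3\ge-1\}$. We drop the index $k$, and let $U$ be as in Lemma \ref{stab}. Near $\supp\nabla\zeta\cap\{x_3\ge-1\}$, both $e$ and $U$ are bounded uniformly in $k$. Below, $C$ depends only on $\Lambda$, while $C_\zeta$ may depend on $\zeta$ and on the sequence, but not on $k$.

By the maximal inequality there is $h=h_k\in(-1,-\frac12)$ such that, with $y:=x_3-h$,
\begin{equation}\label{max}
\int_{B_8\cap\{0<y<s\}}(e-\bb_3)\le C\ve s\qquad\text{for all }s>0.
\end{equation}
Let $\upsilon$ be the measure $\zeta^2Ue\,dx$ on $\{y>0\}$.

\step1 We claim that for $x\in\supp\zeta$ with $s:=y(x)/2>0$,
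\begin{equation}\label{sup}
U(x)\le Cs^{-1}\upsilon(B_s(x))+C_\zeta s^{-3}.
\end{equation}
Let $r$ be the largest radius in $(0,s/4]$ with $\int_{B_r(x)}e\le\ve_0r$. Use Lemma \ref{stab}(b) with $\Psi=\zeta\zeta_s\sqrt{s+\varphi_r}$. Here $\varphi_r$ is centred at $x$, and $\zeta_s$ is a cut-off between $B_{s/4}(x)$ and $B_{s/2}(x)$. We can take
$$\vartheta=C\big(s^{-1/2}\zeta+s^{1/2}|\nabla\zeta|\big)\zeta_{2s}.$$
By \eqref{rad},
$$r^{-1}\upsilon(B_r(x))\le Cs^{-1}\upsilon(B_s(x))+C_\zeta s^{-3}.$$
If $r\ge\min\{s/4,r_\zeta\}$, for a small fixed $r_\zeta>0$, then \eqref{sup} follows from the first bound in \eqref{pot}. Otherwise $\int_{B_r(x)}e=\ve_0r$, so for large $k$ the ball $B_r(x)$ is close to $S$, and $\zeta=1$ on it. The second bound in \eqref{pot} then gives $r^{-1}\upsilon(B_r(x))\ge\ve_0(U(x)-C)$. This proves \eqref{sup}.

\step2 Use Lemma \ref{stab}(b) with $\Psi=\zeta y_+^4$ and $\vartheta=4\zeta y_+^3+|\nabla\zeta|y_+^4$. Since $M_{33}\le e-\bb_3$, we have $T_{33}\ge e-2(e-\bb_3)$. Therefore
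$$56\int y^6d\upsilon-112\int\zeta^2y_+^6\,U(e-\bb_3)\le36\int y^6d\upsilon+C_\zeta.$$
On the slab $\{2^{-j}\le y\le2^{1-j}\}$ we bound $U$ by \eqref{sup}, and then use \eqref{max}. Summing over $j$,
$$\int\zeta^2y_+^6\,U(e-\bb_3)\le C\ve\int y^6d\upsilon+C_\zeta.$$
The integral $\int y^6d\upsilon$ is finite, because $w_k$ is smooth. If $\ve$ is small in terms of $\Lambda$, we conclude that it is at most $C_\zeta$.

By \eqref{sup}, the potentials $U$ are then uniformly bounded near $0$, and so is $G*\mu$. But $\mu(B_r)\ge\ve_0r$ for small $r$ forces $G*\mu(0)=\infty$.
\end{proof}

\begin{prop}\label{prop}
\emph{(i)} If $L=0$, then $S=\emptyset$.

\emph{(ii)} Let $O$ be convex, and let $\xi$ be a $1$-Lipschitz function with $\de_{\mathbf t}\xi=1$ $\|L\|$-a.e. Then every $x\in S$ lies on a chord of $O$ which is contained in $S$, and along which $\xi$ increases at unit speed.
\end{prop}

\begin{proof}
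Let $x\in S$. By Lemma \ref{cone} there are a unit vector $n$ and radii $r\to0$ such that
$$(\mu-n\cdot\BB)(\overline B_{8r}(x))=o(r),$$
and $S\cap\overline B_{3r}(x)$ lies within $o(r)$ of $x+\R n$. Lemma \ref{clear}, rescaled, gives a continuum in $S\cap\overline B_{3r}(x)$ joining $x$ to a point $y=x+3rn+o(r)$. By \eqref{SL} this proves (i).

The continuum has finite length, so it contains a simple rectifiable arc from $x$ to $y$. Its tangent is $\pm\mathbf t$ a.e. Hence in case (ii)
$$|\xi(y)-\xi(x)-n\cdot(y-x)|\le\int_{\overline B_{3r}(x)}|\mathbf t-n|\,d\|L\|=o(r).$$
So for every $\ve>0$ there are points $y\in S\setminus\{x\}$, arbitrarily close to $x$, with $\xi(y)-\xi(x)\ge(1-\ve)|y-x|$.

Now let $\overline B_R(x)\subset O$. Maximize $\xi$ over the points $y\in S\cap\overline B_R(x)$ satisfying this last inequality. By what we have just shown, a maximum point lies on $\de B_R(x)$. Letting $\ve\to0$ gives $y\in S\cap\de B_R(x)$ with $\xi(y)=\xi(x)+R$. Reflecting the target reverses $L$, and so gives $y'\in S\cap\de B_R(x)$ with $\xi(y')=\xi(x)-R$.

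As $\xi$ is $1$-Lipschitz, all these points, for all $R$, lie on one line through $x$. Since $S$ is relatively closed, repeating the argument gives the whole chord.
\end{proof}

\subsection*{Conclusion of the proof}

Assume first that all minimizers of $F_P$ belong to $\M C(P)$. Then \eqref{indec} holds for \emph{all} distinct $x,y\in\Omega$. Otherwise equality holds by \eqref{lip}. A minimizer $u$ of $F_{P-\delta_x+\delta_y}$ would then minimize $F_P$ and satisfy $E(u)<m(P)$, which is impossible in $\M C(P)$.

Conversely, let $P$ be indecomposable and let $u$ minimize $F_P$. Fix $\xi$ attaining the supremum in $\Sigma(u,P)$. By mollification, \eqref{conn} holds for $\xi$, with $d\xi$ understood as the tangential derivative. Hence \eqref{struct} gives $\de_{\mathbf t}\xi=1$ a.e.\ on the current $L$ of any minimizing sequence converging weakly to $u$.

Suppose that $u$ is not smooth near some $x_0\in\Omega\setminus A$. Let $O\ni x_0$ be an ellipsoid with $\overline O\subset\Omega\setminus A$. Take a minimizing sequence $u_k\rightharpoonup u$ which is smooth off $A$. By Proposition \ref{zero} we can replace $u_k$ in $O$ by a smooth minimizer with the same boundary values. The new sequence is still minimizing.

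Its weak limit is a minimizer which equals $u$ outside $O$. By \eqref{eps}, \eqref{SL} and (D), both maps are analytic outside a closed set of dimension at most one. The complement of that set is connected, so the two maps coincide.

Thus $x_0$ belongs to the concentration set of the new sequence. By Proposition \ref{prop} and \eqref{SL}, its current $L$ contains a chord of $O$ through $x_0$, with positive multiplicity and oriented by increasing $\xi$. The direction of this chord does not depend on $O$. Indeed, two segments along which $\xi$ has unit slope cannot cross at an interior point.

Let $(x,y)$ be the maximal oriented open segment in $\Omega\setminus A$ through $x_0$ with this direction. Any compact subsegment $[x',y']$ containing $x_0$ lies in a suitable thin ellipsoid $O$. It is therefore contained in a current $L$ satisfying \eqref{conn} and \eqref{struct}.

By Proposition \ref{bdry}, $\de L$ is supported in a convex set $\{\dd\ge\dd_0\}$, where $\dd_0>0$ depends only on $u$ and $A$. Since $L$ has least mass, it is supported there too. Hence $x,y\notin\de\Omega$, that is, $x,y\in A$. Removing $[x',y']$ from $L$ gives
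$$m(P-\delta_{x'}+\delta_{y'})\le E(u)+2\pi\big(\mass(L)-|x'-y'|\big)=m(P)-2\pi|x'-y'|.$$
Letting $x'\to x$ and $y'\to y$ contradicts \eqref{indec}.

So $u$ is smooth on $\overline\Omega\setminus A$, and $\dive\bb(u)=2\pi P'$ for a charge $P'$ supported in $A$. If $P'\ne P$, then by \cite{bcl} $\Sigma(u,P)$ is the length of a system of segments with endpoints in $A$. Removing one of them again contradicts \eqref{indec}. Hence $u\in\M C(P)$ and $E(u)=m(P)$. In particular, weakly convergent minimizing sequences converge strongly. \hfill$\square$

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The charge $(\deg g)\delta_a$ is trivially indecomposable.

(iii) If \eqref{indec} fails for $x,y\in A$, replace $P$ by $P-\delta_x+\delta_y$. Minimizers for the new charge are minimizers of $F_P$. Each such step lowers $m$ by at least $2\pi$ times the least distance between points of $A$. So after finitely many steps we reach an indecomposable charge supported in $A$.

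(ii) Choose coordinates $(w,x_3)\in\C\times\R$ in which the points $a_i=(w_i,z_i)$ have distinct $w_i$. Let $c(s)=\exp(-1/s)$ for $s>0$ and $c(s)=0$ otherwise. Define $v$ in stereographic coordinates by
$$f:=\sum_i\Big(\frac{\ve\,c\big((\operatorname{sign}d_i)(x_3-z_i)\big)}{w-w_i}\Big)^{|d_i|},$$
and put $g:=v|_{\de\Omega}$. Then $v$ is smooth off $A$ and belongs to $\M C(P)$. For any map written in these coordinates,
\begin{equation}\label{bog}
e-\bb_3=\frac{|\de_3f|^2+4|\de_{\bar w}f|^2}{(1+|f|^2)^2}.
\end{equation}
Hence $\int(e(v)-\bb_3(v))=O(\ve^2|\log\ve|)$. Every $v'\in\M C(P-\delta_{a_i}+\delta_{a_j})$ therefore satisfies
$$E(v')\ge\int\bb_3(v')\ge\int\bb_3(v)-2\pi|z_i-z_j|\ge m(P)-2\pi|z_i-z_j|-O(\ve^2|\log\ve|).$$
Since $|z_i-z_j|<|a_i-a_j|$, the charge $P$ is indecomposable for small $\ve$.
\end{proof}

\section{Proof of Theorem \ref{trm2}}

As in \cite{riv95}, we insert a sequence of small dipoles. Theorem \ref{trm1} will allow us to keep all singularities inside $K$. Call a segment \emph{degenerate} for $u$ if, at each of its points, $\nabla u$ vanishes on the plane normal to the segment.

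\subsection*{Inserting one dipole}

The first lemma is a version of the strict dipole constructions of \cite{bc,hlp,riv95} along a given segment.

\begin{lemma}\label{dipole}
Let $u\in\M C(P)$ be harmonic, and let $[a,b]\subset\Omega\setminus A$ be non-degenerate. Then, possibly after exchanging $a$ and $b$,
$$m(P+\delta_a-\delta_b)<E(u)+2\pi|a-b|.$$
\end{lemma}

\begin{proof}
Place the segment on the $x_3$-axis, with the origin at an interior point where the transversal derivative is not zero. Near $0$ write $u$ as $f$ in stereographic coordinates. After a rotation reversing the axis, if necessary, we have $\de_{\bar w}f(0)\ne0$.

Let $f_s:=f+sc\,\eta_1(w)\eta_2(x_3)^2/w$, where $|c|=1$ and $s>0$. Here $\eta_1$ and $\eta_2$ are smooth with small supports, $\eta_1=1$ near $0$, and $\eta_2\ne0$ exactly on an interval $J\ni0$. The flux through each horizontal slice over $J$ increases by $2\pi$. So $f_s$ has new singularities of degrees $\pm1$ at the ends of $J$, and $\int\bb_3$ increases by $2\pi|J|$.

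Now use \eqref{bog}. The square of the $x_3$-derivative of the added term contributes $O(s^2|\log s|)$. The other terms can be differentiated at $s=0$ by dominated convergence. Since $\bb_3$ is a null Lagrangian and $u$ is harmonic, their derivative reduces to the contribution of $\de_{\bar w}(1/w)=\pi\delta_0$. Thus
$$E(f_s)=E(u)+2\pi|J|-8\pi s\re\int_J\frac{c\,\overline{\de_{\bar w}f}}{(1+|f|^2)^2}\,\eta_2^2\,dx_3+o(s),$$
with the integral taken along the axis. For short $J$, suitable $c$ and small $s$, this is less than $E(u)+2\pi|J|$. Move the two new charges to $a$ and $b$ by \eqref{lip}.
\end{proof}

\begin{lemma}\label{chords}
Let $u$ be a non-constant analytic harmonic map on $\Omega\setminus A$, and let $O$ be an open set meeting $K$. Then there are $p\in K\cap O\setminus A$ and non-degenerate segments with distinct endpoints in $K$ which shrink to $p$.
\end{lemma}

\begin{proof}
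Otherwise there is a ball $O'$ meeting $K$ such that all chords of $K\cap O'$ are degenerate. Each point of $K\cap O'$ is an endpoint of two non-parallel chords, so $\nabla u=0$ on $K\cap O'$.

Let $k\ge2$ be the least order of vanishing of $u-u(p)$ at points $p\in K\cap O'$, and fix $p$ where it is attained. The leading term at $p$ has harmonic components. So some derivative of order $k-2$ of a component of $u$ has a non-zero traceless Hessian at $p$, which has rank at least two. Its gradient vanishes on $K\cap O'$. Hence $K$ lies, near $p$, on a regular analytic curve $\gamma$, parametrized by arclength.

As $K$ has no isolated points, analyticity shows that near $p$ the order of vanishing is $k$ all along $\gamma$, and that all chords of $\gamma$ are degenerate. Since $K$ is nowhere collinear, there is such a point $\gamma(s)$ with $\gamma''(s)\ne0$.

The leading term of $u$ at $\gamma(s)$ is invariant in the direction $\gamma'(s)$. So its components have the form $\re(cw^k)$ in the normal variable $w$. Its gradient is normal to $\gamma'(s)$ and does not vanish for $w\ne0$. The chord from $\gamma(s-\ve)$ to $\gamma(s+\ve)$ has midpoint $\gamma(s)+\frac12\ve^2\gamma''(s)+O(\ve^4)$, and its direction tends to $\gamma'(s)$. For small $\ve$ it is therefore not degenerate, a contradiction.
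\end{proof}

For indecomposable $P$, let $\M M(P)\subset\M C(P)$ be the set of minimizers. It is compact in $H^1$ by Theorem \ref{trm1}.

\begin{lemma}\label{insert}
Let $g$ be non-constant, $P$ indecomposable, $O$ an open set meeting $K$, and $\ve>0$. Then there are distinct $a,b\in K\cap O\setminus A$ and an integer $k\ge1$ with $k|a-b|<\ve$ such that $P':=P+k(\delta_a-\delta_b)$ is indecomposable, and $\M M(P')$ lies in the $\ve$-neighbourhood of $\M M(P)$ in $H^1$.
\end{lemma}

\begin{proof}
Apply Lemmas \ref{chords} and \ref{dipole} to some $u\in\M M(P)$. We get $a_j,b_j\to p\notin A$ such that, with $D_j:=\delta_{a_j}-\delta_{b_j}$ and $\ell_j:=|a_j-b_j|$,
\begin{equation}\label{strict}
m(P+D_j)<m(P)+2\pi\ell_j.
\end{equation}
Let $k_j$ be the largest integer $k\ge1$ with
$$m(P+kD_j)\le m(P+D_j)-2\pi(k-1)\ell_j.$$
It is finite because $m\ge0$. Put $P_j:=P+k_jD_j$.

If $v_j\in\M C(P_j)$ and $v_j\rightharpoonup v$, then the argument leading to \eqref{conn}, with $p$ added to $A$, gives $F_P(v)\le\liminf E(v_j)$. Hence $\liminf m(P_j)\ge m(P)$. It follows that $k_j\ell_j\to0$ and $m(P_j)\to m(P)$.

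Suppose that \eqref{indec} fails for $P_j$ at a pair $(x_j,y_j)$, for infinitely many $j$. The pair $(b_j,a_j)$ is excluded by the maximality of $k_j$. The pair $(a_j,b_j)$ is excluded by \eqref{strict} if $k_j=1$. If $k_j\ge2$ it is excluded because, by \eqref{lip},
$$m(P_j-D_j)\ge m(P+D_j)-2\pi(k_j-2)\ell_j>m(P_j).$$
So a subsequence of $(x_j,y_j)$ converges to a pair of distinct points $x,y\in A\cup\{p\}$. By \eqref{lip},
$$m(P)=m(P-\delta_x+\delta_y)+2\pi|x-y|.$$
But we saw in the proof of Theorem \ref{trm1} that an indecomposable charge satisfies \eqref{indec} for all distinct points of $\Omega$. Hence $P_j$ is indecomposable for large $j$.

Finally, any weak limit $v$ of maps $v_j\in\M M(P_j)$ minimizes $F_P$. By Theorem \ref{trm1}, $v\in\M M(P)$ and $E(v)=m(P)=\lim E(v_j)$. So the convergence is strong, and $P'=P_j$ works for large $j$.
\end{proof}

\subsection*{Passing to the limit}

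Let $O_1,O_2,\dots$ be balls in $\Omega$ meeting $K$, such that every neighbourhood of a point of $K$ contains one of them. Start from the indecomposable charge $P_0:=(\deg g)\delta_{a_0}$, with $a_0\in K$. Lemma \ref{insert} gives inductively indecomposable charges
$$P_n=P_{n-1}+k_n(\delta_{a_n}-\delta_{b_n}),\qquad a_n,b_n\in K\cap O_n.$$
After step $n$, choose $r_n>0$ so that $B_{r_n}(a_n)\subset O_n$ contains no other point of $\supp P_n$. At step $n$ use
$$\ve=2^{-n}\min\{1,r_1,\dots,r_{n-1}\}.$$
Then $\sum_{l>n}k_l|a_l-b_l|\le r_n/2$. Moreover, for $l>n$ the set $\M M(P_l)$ lies within $2^{-n}$ of the compact set $\M M(P_n)$. So we can pick $u_n\in\M M(P_n)$ such that a subsequence converges strongly in $H^1$ to a map $u\in H^1_g$. This map is weakly harmonic.

On $\Omega\setminus K$ the $u_n$ are smooth minimizers. By strong convergence their limit has $L=0$. Proposition \ref{prop}(i) shows that $u$ is smooth there.

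Let $x_0\in\de\Omega\setminus\overline K$. For fields supported near $x_0$, each $u_n$ satisfies the conclusions of Lemma \ref{var}, with constants independent of $n$. They pass to $u$, with $\mu=e(u)dx$. The proof of Proposition \ref{bdry} near $x_0$ uses only these conclusions, their consequences \eqref{mon} and \eqref{eps}, and the harmonic map equation. Hence $u$ is smooth on $\overline\Omega\setminus\overline K$.

Finally, let $\xi_n:=(r_n-|x-a_n|)_+$. By strong convergence,
$$\frac1{2\pi}\langle\dive\bb(u),\xi_n\rangle=\lim_{l\to\infty}\langle P_l,\xi_n\rangle\ge k_nr_n-\frac{r_n}2>0.$$
So the support of $\dive\bb(u)$ meets every $O_n$, and therefore contains $K$. If $u$ were essentially continuous at a point, then near that point it would take values in a small cap, on which the area form is exact. This would give $\dive\bb(u)=0$ there. Hence $u$ is essentially discontinuous at every point of $K$. \hfill$\square$

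\end{document}
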